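\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bp}{\mathbf{p}}

\title{The Chern class for $K_{2m-1}$ and cyclic multiple polylogarithms}
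\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$K$-theory, Chern class, polylogarithm}
\subjclass{19F27, 11G55, 20G10}

\begin{document}

\begin{abstract}
We extend to every weight $m$ the comparison between the \'etale Chern class $c_\zeta$ on $K_3$ and the cyclic quantum dilogarithm. Under the weight $m$ form of the hypothesis of Calegari, Garoufalidis and Zagier on roots of unity, cyclic multiple polylogarithms define a map $R_\zeta$ on the whole of $K_{2m-1}(F;\Z/N)$, and $R_\zeta=c_\zeta^{\pm1}$. A second formula determines $c_\zeta$, up to a universal sign, for every field $F$ and every $N$ invertible in $F$.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field, let $N$ be a power of a prime $\ell\neq\mathrm{char}(F)$ and let $F_N=F(\zeta)$, where $\zeta$ has order $N$. For each $m\geq1$, Soul\'e's Chern class gives a homomorphism
\[
c_\zeta:K_{2m-1}(F;\Z/N)\to F_N^\times/(F_N^\times)^N .
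\]
(A general modulus splits into prime powers.) For $m=2$ and $\mu_N(F)=\{1\}$, Calegari, Garoufalidis and Zagier (\cite{cgz}) built another map $R_\zeta$ from the cyclic quantum dilogarithm $D_\zeta(x)=\prod_{k=1}^{N-1}(1-\zeta^kx)^k$. They form a product of values of $D_\zeta$ in a Kummer extension of $F_N$ and then descend it. For number fields, with finitely many $\ell$ excluded, they proved that $R_\zeta=c_\zeta^\gamma$ for an unknown unit $\gamma$ (\cite[Theorem 1.6]{cgz}), and they left higher weights for later work. Hutchinson (\cite{hut}) addressed the value of $\gamma$ for odd $N$ by evaluating $c_\zeta$ on a torsion element $\eta_\zeta$.

Here we treat all weights. To a sufficiently general $m\times m$ matrix $B$ we attach a Kummer class $P_\zeta(B)$. Over the $m$th field $F^{(m)}$ of a canonical tower of Kummer extensions it is a product of $(m!)^2$ cyclic multiple polylogarithms. These are computed by nested radicals, and for $m=2$ by $D_\zeta$. To a class $\xi\in H_{2m-1}(\GL_n(F),\Z/N)$, for any $n\geq m$ and infinite $F$, we attach an explicit sum $\partial\xi$ of such matrices. Theorem \ref{thm:main} states that
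\[
c_\zeta(\xi)=P_\zeta(\partial\xi)^{\pm1}\quad\text{modulo $N$th powers in $F^{(m)}$.}
\]
If $[F(\mu_\ell):F]\geq m$, which for $m=2$ is the condition $\mu_N(F)=\{1\}$, then $P_\zeta(\partial\xi)$ has a canonical descent $R_\zeta(\xi)$ to $F_N$, and $R_\zeta=c_\zeta^{\pm1}$.

Theorem \ref{thm:exact} removes the condition on roots of unity. For every field and every $\ell$, including $\ell=2$, it writes $c_\zeta(\xi)$ as a product of classes $P_\zeta(B)$ in a \emph{regular} extension of $F_N$, so that no information is lost. In that theorem $P_\zeta(B)$ is specified by the Galois action on the homology of a pair of simplices. We prove its factorization into polylogarithms only over the Kummer tower. In both theorems the sign is universal and reflects orientation conventions; we do not determine it.

The exponent $\pm1$ disagrees with the value $\gamma=2$ stated in \cite{hut}. In fact $c_\zeta(\eta_\zeta)=\zeta^{\pm2}$ rather than $\zeta$. We check this directly, in all weights, and locate the discrepancy.

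Formulas in higher weight have been much studied over $\C$ and with rational coefficients. Hanamura and MacPherson (\cite{hm}) construct Grassmannian polylogarithms geometrically, and Goncharov (\cite{gon1,gon2}) constructs Chern classes from flags and hypersimplices, a device we borrow. The closest recent work is that of Kupers, Rudenko and Sierra (\cite{krs1,krs2}). They give an explicit $(2m-1)$-cocycle on $\GL_m(F)$ with values in a Lie coalgebra of polylogarithms. That coalgebra is a $\Q$-vector space, so it does not see torsion or finite coefficients. We know of no earlier formula for $c_\zeta$ on all of $K_{2m-1}(F;\Z/N)$ when $m\geq3$. Pairs of simplices come from \cite{aomoto,bvgs}, and Proposition \ref{prop:pencil} is a mod $N$ version of a formula of Charlton, Gangl and Radchenko (\cite{cgr}). The characters of section \ref{sec:cyc} are reductions of Wojtkowiak's $\ell$-adic iterated integrals (\cite{woj}); their computation by radicals follows ideas of \cite{ai,nw}. Flattenings are modelled on those of Neumann (\cite{neu}).

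Section \ref{sec:back} fixes notation for Chern classes and describes the tower. Section \ref{sec:P} defines $P_\zeta$ and states the two theorems. Theorem \ref{thm:exact} is proved in section \ref{sec:bott} and Theorem \ref{thm:main} in section \ref{sec:flags}. We return to $\eta_\zeta$ in section \ref{sec:eta}.

\section{Some background}\label{sec:back}

Homology has coefficients in $\Lambda=\Z/N$ unless others are shown. Let $\bar F$ be a separable closure of $F$, let $G_F$ be its Galois group and let $\chi:G_F\to\Lambda^\times$ be the cyclotomic character. We use $\zeta$ to identify the group $\Lambda(j)=\mu_N^{\otimes j}$ with $\Lambda$. For a field $L\supset F_N$, Kummer theory then identifies $L^\times/N:=L^\times/(L^\times)^N$ with the group of continuous characters $G_L\to\Lambda$. A sign $\pm$ never depends on $F$, on $N$ or on the class being evaluated.

\subsection{Chern classes}
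For a variety $Y$ over $F$, let $C(Y)$ be the $\Lambda$-dual of the Godement complex computing $H^\bullet_{\text{\'et}}(Y_{\bar F},\Lambda)$, and let $H_\bullet(Y)$ be its homology. This complex is functorial in $Y$ and carries an action of $G_F$, viewed as an abstract group.

Let $V=F^n$ and $\Gamma=\GL_n(F)$. The representation $V$ has Chern classes $c_m(V)\in H^{2m}(\Gamma\times G_F,\Lambda(m))$. The slant product with $\xi\in H_{2m-1}(\Gamma)$ is a class $\bar c_{m,1}(\xi)\in H^1(F,\Lambda(m))$. We write $c_\zeta(\xi)\in F_N^\times/N$ for its restriction to $G_{F_N}$. The Chern class on $K_{2m-1}(F;\Z/N)$ is obtained by composing with the Hurewicz map (\cite[II.2]{soule}). So it suffices to compute $c_\zeta$ on $H_{2m-1}(\GL_n(F))$ for all $n\geq m$.

\begin{lem}\label{lem:euler}
Let $M$ be the fibre of $c_m(V):\Lambda\to\Lambda(m)[2m]$ in the derived category of $\Lambda[\Gamma\times G_F]$-modules. Represent $\xi$ by a cycle on a finite complex $\Sigma\to B\Gamma$ of dimension $2m-1$.
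\begin{enumerate}
\item There is an exact sequence
\[
0\to H_0(\Sigma)(m)\to H_{2m-1}(\Sigma,M)\to H_{2m-1}(\Sigma)\to0 .
\]
If $\tilde\xi$ lifts $\xi$ and $\sigma\in G_{F_N}$, then the $0$-cycle $(\sigma-1)\tilde\xi$ has degree $\pm c_\zeta(\xi)(\sigma)$.
\item If $n=m$ then $M\simeq C(V\setminus0)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The sequence is exact because $H_{2m}(\Sigma)=0$. The complex $C_\bullet(\Sigma,M)$ is the fibre of the cap product with $c_m(V)$. Pulling back along $\xi$ and pushing out along the degree gives the fibre of the slant product $\Lambda[2m-1]\to\Lambda(m)[2m]$. This is the extension with class $\pm\bar c_{m,1}(\xi)$.

(2) This is the Gysin triangle, since the Euler class is the top Chern class.
\end{proof}

\subsection{A tower of Kummer extensions}
Put $G^1=G_{F_N}$, and let $G^{j+1}$ be the subgroup generated by the elements
\[
g\sigma g^{-1}\sigma^{-q}\qquad(g\in G_F,\ \sigma\in G^j,\ q\in\Z,\ q\equiv\chi(g)^j \bmod N).
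\]
Let $F^{(j)}$ be the fixed field of $G^j$. Thus $F^{(j+1)}$ is the largest abelian extension of $F^{(j)}$ of exponent $N$, Galois over $F$, on whose group $G_F$ acts by $\chi^j$. In particular $F^{(2)}$ contains the $N$th roots of all elements of $F$, which generate the field used in \cite{cgz}.

By a \emph{mixed Tate module} we mean a finite continuous $\Lambda[G_F]$-module $M$ with a finite decreasing filtration $M_r$ by submodules, such that $G_F$ acts on $\gr_rM$ by $\chi^r$.

\begin{lem}\label{lem:tower}\
\begin{enumerate}
\item The $\chi^{1-m}$-eigenspace of $F_N^\times/N$ contains $c_\zeta(\xi)$. If $[F(\mu_\ell):F]\geq m$, it injects into $F^{(m)\times}/N$.
\item Let $\cE=\bigoplus_{j\in\Z}\cE^j$ be a graded $\Lambda$-algebra with a central element $t$ of degree $-1$ and a homomorphism $G_F\to(\cE^0)^\times$. Suppose that $\sigma-1\in t\cE^1$ for $\sigma\in G^1$, and that $gug^{-1}-\chi(g)^ju\in t\cE^{j+1}$ for $g\in G_F$ and $u\in\cE^j$. Then $\sigma-1\in t^j\cE^j$ for $\sigma\in G^j$.
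\item If $M$ is a mixed Tate module and $\sigma$ fixes $F^{(j)}$, then $(\sigma-1)M_r\subset M_{r+j}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The eigenspace consists of the characters $c$ with $c(g\sigma g^{-1})=\chi(g)^mc(\sigma)$. If such a $c$ kills $G^{j+1}$, then $(\chi(g)^m-\chi(g)^j)c$ kills $G^j$. For $0<j<m$ the hypothesis provides a $g$ making this factor a unit.

(2) If $\sigma=1+t^ju$, then modulo $t^{2j}\cE^{2j}$ we have $g\sigma g^{-1}\sigma^{-q}\equiv1+t^j(gug^{-1}-qu)$. Now use induction.

(3) Apply (2), taking for $\cE^j$ the endomorphisms which raise the filtration by $j$, and use continuity.
\end{proof}

\section{The elements $P_\zeta(\ba)$ and $P_\zeta(B)$}\label{sec:P}

\subsection{Cyclic multiple polylogarithms}\label{sec:cyc}
Let $\ba=[a_0;a_1,\ldots,a_m;a_{m+1}]$ be a list of distinct elements of $F$. Let $S$ be the complement in $\mathbb A^1$ of finitely many rational points, including $a_1,\ldots,a_m$ but not $a_0$ or $a_{m+1}$. We compose paths from left to right.

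The pro-$\ell$ fundamental group $\pi$ of $(S_{\bar F},a_0)$ is free on inertia generators $x_a$, one for each finite puncture. We normalize $x_a$ to multiply $(z-a)^{1/N}$ by $\zeta$. Then $\Lambda[[\pi]]$ is the ring of noncommutative power series in the $X_a=x_a-1$. Let $\mathfrak I$ be its augmentation ideal, and let $\langle f\mid a_1,\ldots,a_m\rangle$ be the coefficient of $X_{a_1}\cdots X_{a_m}$ in $f\in\pi$.

Choose a path $\gamma$ from $a_0$ to $a_{m+1}$ and write $\sigma(\gamma)=f_\sigma\gamma$. The module $\Lambda[[\pi]]\gamma/\mathfrak I^{m+1}\gamma$ is mixed Tate, with $\gr_r=H_1(S)^{\otimes r}$. By Lemma \ref{lem:tower}, if $\sigma$ fixes $F^{(m)}$ then $f_\sigma-1\in\mathfrak I^m$, and its class in $\gr_m$ is additive in $\sigma$ and independent of $\gamma$. We define the \emph{cyclic multiple polylogarithm} $P_\zeta(\ba)\in F^{(m)\times}/N$ by
\[
P_\zeta(\ba)(\sigma)=\langle f_\sigma\mid a_1,\ldots,a_m\rangle .
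\]
It does not depend on $S$ or on the generators.

To compute it, puncture only at $a_1,\ldots,a_m$ and write $x_j=x_{a_j}$. Consider the covering with coordinate
\[
w=\Bigl(\frac{z-a_1}{a_0-a_1}\Bigr)^{1/N},\qquad w(a_0)=1 .
\]
For $2\leq j\leq m$ the lift of $x_j$ encircles a point $w=b_j$ above $a_j$, and the lift of $x_1^kx_jx_1^{-k}$ encircles $\zeta^kb_j$. These loops, for $0\leq k<N$, together with $x_1^N$, are inertia generators for the punctured $w$-line.

\begin{lem}\label{lem:rec}
Suppose that $f\in\pi$ multiplies $w$ by $\zeta^{k_1}$, and put $f'=fx_1^{-k_1}$. Then $\langle f\mid a_1\rangle=k_1$, and for $m\geq2$
\[
\langle f\mid a_1,\ldots,a_m\rangle=\sum_{k_2,\ldots,k_m=0}^{N-1}k_2\,\langle f'\mid\zeta^{k_2}b_2,\ldots,\zeta^{k_m}b_m\rangle .
\]
\end{lem}

\begin{proof}
By continuity we may assume that $f'$ is a word in the generators upstairs. Since the $a_j$ are distinct, the left side counts the subsequences $x_1^{\pm1},\ldots,x_m^{\pm1}$ of the word $f$, each weighted by the product of its exponents. The letters $x_j^{\pm1}$ of $f$ with $j\geq2$ correspond to the letters $x_1^kx_j^{\pm1}x_1^{-k}$ of $f'$. The total exponent of $x_1$ before such a letter is $k$ modulo $N$.
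\end{proof}

Iterating the lemma computes $P_\zeta(\ba)(\sigma)$ from the action of $\sigma$ on finitely many nested radicals of depth at most $m$. The corresponding product is defined by $\mathcal D(a_0;a_1;z)=(z-a_1)/(a_0-a_1)$ and
\[
\mathcal D(a_0;a_1,\ldots,a_m;z)=\prod_{k_2,\ldots,k_m=0}^{N-1}\mathcal D(1;\zeta^{k_2}b_2,\ldots,\zeta^{k_m}b_m;w)^{k_2}.
\]
Let $\mathcal D(\ba)$ be its value at the end of $\gamma$.

\begin{cor}
If $L\supset F^{(m)}$ contains the radicals occurring in $\mathcal D(\ba)$, then $P_\zeta(\ba)=\mathcal D(\ba)$ in $L^\times/N$. For $m=2$ we may take $L=F^{(2)}$, and
\[
P_\zeta(\ba)=b_3^{N(N-1)/2}\,\frac{D_\zeta(b_2/b_3)}{D_\zeta(b_2)},\qquad b_j^N=\frac{a_j-a_1}{a_0-a_1}.
\]
\end{cor}

\begin{proof}
Each of the successive coordinates $w$ of depth less than $m$ is a power series over $L$ at $a_0$, and its value at the end of $\gamma$ lies in $L$. For $\sigma\in G_L$ it therefore has the same value at the end of $\sigma(\gamma)$. So when Lemma \ref{lem:rec} is iterated on $f_\sigma$, the exponents $k_1$ vanish until the last step. There they are the Kummer characters of the factors of $\mathcal D(\ba)$.
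\end{proof}

For $m\geq3$ the passage to $L$ can lose information, and Lemma \ref{lem:rec} is the more precise statement.

\subsection{Pairs of simplices}
Let $B=(b_{ij})$ be a matrix over $F$, with ordered sets $I_B$ of rows and $J_B$ of columns. Border it with a $0$th row and a $0$th column of ones to obtain $\hat B$. We call $B$ \emph{generic} if no minor of $\hat B$ vanishes. For a face $e$ of the simplex with vertex set $\{0\}\cup J_B$, put
\[
Y_e=\Bigl\{(t_j)_{j\in e}\ \Big|\ \sum_jt_j=1,\quad y_i:=\sum_jb_{ij}t_j\neq0\ \text{ for } i\in I_B\Bigr\}.
\]
Let $\partial Y_e$ be the union of the $Y_{e'}$ for the proper faces $e'$ of $e$, and put
\[
\cH_e=H_{\dim e}(Y_e,\partial Y_e),\qquad \cH(B)=\cH_{\{0\}\cup J_B}.
\]
Deleting a row (by inclusion) or a column (by taking a boundary face) induces maps between these modules. Let $Z^r(e)$ be the module of simplicial $r$-cocycles on $e$. Part (1) below gives $\gr_0\cH(B)=\Lambda$, and a \emph{flattening} of $B$ is a lift of $1$ to $\cH(B)$.

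\begin{lem}\label{lem:flat}
Let $B$ be generic.
\begin{enumerate}
\item The pair $(Y_e,\partial Y_e)$ has homology only in degree $\dim e$. The module $\cH_e$ is mixed Tate, with $\gr_r\cH_e=H_r(\Gm^{I_B})\otimes Z^r(e)$, compatibly with deletions.
\item A flattening of $B$ is the same as a compatible system of flattenings of its square submatrices. If $B$ is square of size $r\geq1$, every compatible system for the smaller square submatrices extends to $B$, and the extensions form a torsor under $\gr_r\cH(B)=\Lambda(r)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The variety $Y_e$ is the complement of hyperplanes in general position in projective space. So $y:Y_e\to\Gm^{I_B}$ is an isomorphism on $H_r$ for $r\leq\dim e$, and $H_r(Y_e)=0$ for $r>\dim e$. (Remove the hyperplanes one at a time and use the Gysin sequence.) The relative complex, shifted by $-\dim e$, is the total complex of the $C(Y_{e'})[-\dim e']$ for $\emptyset\neq e'\subset e$. Filter each $C(Y_{e'})$ by its truncations $\tau_{\geq r}$. The $r$th graded piece is $H_r(\Gm^{I_B})[r]$ tensored with the part of the cochain complex of $e$ in degrees $\geq r$. The only cohomology of that part is $Z^r(e)$, in degree $r$.

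(2) A cocycle may be prescribed freely on the faces containing $0$, and is determined by those values. Hence $u\in\gr_r\cH(B)$ has coordinates $u_{IJ}$ indexed by the $r\times r$ submatrices $B_{IJ}$. To obtain $u_{IJ}$, pair with the product of the Kummer classes of the $y_i$, $i\in I$, and evaluate on $\{0\}\cup J$. Passing to a submatrix forgets coordinates. The assertions follow by induction along the filtration.
\end{proof}

Let $B$ be generic of size $m\times m$. Suppose given compatible flattenings of its smaller square submatrices, fixed by $G_L$ for some $L\supset F_N$. Extend them to a flattening $\kappa$ of $B$, and define $P_\zeta(B)\in L^\times/N$ by
\[
P_\zeta(B)(\sigma)=(\sigma-1)\kappa\in\gr_m\cH(B)=\Lambda .
\]
This does not depend on the extension $\kappa$. For $m=1$ it is the class of the entry of $B$. By Lemma \ref{lem:tower} we may always take $L=F^{(m)}$, and then $P_\zeta(B)$ depends on $B$ alone.

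Let $\mathbf 1$ denote a matrix all of whose entries are $1$. For $|I|=|J|$ put
\[
z_{IJ}=\frac{\det B_{IJ}}{\det(B_{IJ}-\mathbf 1)},\qquad z_{\emptyset\emptyset}=1 .
\]
We call a square matrix $B$ \emph{admissible} if it is generic and these numbers are distinct.

\begin{prop}\label{prop:pencil}
If $B$ is admissible of size $m$, then in $F^{(m)\times}/N$
\[
P_\zeta(B)=\prod_{\rho,\rho'\in\mathfrak S_m}P_\zeta([1;z_{I_1J_1},\ldots,z_{I_mJ_m};0])^{\mathrm{sgn}(\rho\rho')},
\]
where $I_r=\rho\{1,\ldots,r\}$ and $J_r=\rho'\{1,\ldots,r\}$.
\end{prop}

\begin{proof}
Let $S$ be the line punctured at the $z_{IJ}$ with $I\neq\emptyset$. For $s\in S$, replace each $Y_J$ with $0\notin J$ by the slice $t_0=s$ of $Y_{\{0\}\cup J}$. On the affine space containing $Y_{\{0\}\cup J}$, the $y_i$ with $i\in I$ are coordinates whenever $|I|=|J|$. By Cramer's rule, $t_0=z_{IJ}$ at their origin. The configuration at infinity does not depend on $s$. So the hyperplanes in each slice stay in general position.

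We obtain a filtered local system on $S$, with constant graded pieces as in Lemma \ref{lem:flat}. Its fibre at $s\neq1$ is $\cH(s\mathbf 1+(1-s)B)$. At $s=1$ all the varieties contain the rational point $Y_{\{0\}}$. This point defines a $G_F$-invariant element $\delta$ of the fibre, lifting $1\in\gr_0$.

We claim that, for $a=z_{IJ}$ and $|I|=r$, the operator $X_a$ on the associated graded module has only one nonzero coordinate, namely
\begin{equation}\label{eq:mono}
(uX_a)_{IJ}=\sum_{p,q=1}^r(-1)^{p+q}\,u_{I\setminus i_p,\,J\setminus j_q}.
\end{equation}
Here $i_p$ and $j_q$ list $I$ and $J$ in order. The extension between two consecutive graded pieces is a matrix of classes in $H^1(S,\mu_N)$, and the operators $X_a$ are its residues. These classes exist in the universal family over the connected $\Z[1/\ell]$-scheme of admissible matrices, on which the residues are constant. So we may work over $\C$.

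There a flat section is a family of chains $c_e(s)$, the boundary of each being the alternating sum of those attached to its faces. Put $\omega_I=\bigwedge_{i\in I}d\log y_i$ and $A_{IJ}(s)=\int_{c_{\{0\}\cup J}(s)}\omega_I$. On $Y_{\{0\}\cup J}$ the function $t_0-z_{IJ}$ is a linear form in the $y_i$, $i\in I$. Contracting the identity $d\log(t_0-z_{IJ})\wedge\omega_I=0$ with the Euler vector field gives
\[
\omega_I=d\log(t_0-z_{IJ})\wedge\sum_p(-1)^{p-1}\omega_{I\setminus i_p}.
\]
Only the face $c_J$ moves off its hyperplane, and it is homologous to $\sum_q(-1)^{q-1}c_{\{0\}\cup J\setminus j_q}$. Hence
\[
dA_{IJ}=\sum_{p,q}(-1)^{p+q}A_{I\setminus i_p,\,J\setminus j_q}\;d\log(s-z_{IJ}).
\]
For a section in filtration $r-1$, the periods on the right are the constants $(2\pi i)^{r-1}u_{I\setminus i_p,J\setminus j_q}$. Integrating around the punctures proves the claim.

Let $\gamma$ be a path from $1$ to $0$. The transport $\delta\gamma$ is a flattening of $B$, and $(\sigma-1)(\delta\gamma)=\delta(f_\sigma-1)\gamma$. If $\sigma$ fixes $F^{(m)}$ then $f_\sigma-1\in\mathfrak I^m$, so this equals
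\[
\sum_{a_1,\ldots,a_m}\langle f_\sigma\mid a_1,\ldots,a_m\rangle\;\delta X_{a_1}\cdots X_{a_m}.
\]
By \eqref{eq:mono}, only the sequences $a_r=z_{I_rJ_r}$ contribute, and they do so with coefficient $\mathrm{sgn}(\rho\rho')$.
\end{proof}

\subsection{The two formulas}\label{sec:statements}
Suppose first that $F$ is infinite. (A finite field may be replaced by $F(t)$ without loss.) Let $n\geq m$, and put
\[
k=n-m,\qquad U=F^{k+1},\qquad E=V\oplus U .
\]
Let $\Gamma$ act trivially on $U$, and fix a complete flag $\Psi_*$ in $U$. Superscripts on flags denote dimensions.

Consider tuples $\bp=(p_0,\ldots,p_q)$, where $p_r$ consists of a complete flag $\Phi_r$ in $E$ and a complete flag $\Psi_r$ in $V$. For multi-indices $\bi=(i_r)$ and $\bj=(j_r;j_*)$, put $\Phi^\bi=\sum_r\Phi_r^{i_r}$ and $\Psi^\bj=\Psi_*^{j_*}+\sum_r\Psi_r^{j_r}$. We require that, for all $\bi$ and $\bj$,
\begin{equation}\label{eq:trans}
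\dim(\Phi^\bi+\Psi^\bj)=\min\Bigl\{|\bi|+j_*+\min\Bigl(n,\sum_{r=0}^qj_r\Bigr),\ \dim E\Bigr\}.
\end{equation}

Let $q=2m-1$. Take $\bi=(i_0,\ldots,i_m)$ and $\bj=(j_m,\ldots,j_{2m-1};j_*)$, each with sum $k$, the remaining entries being $0$. Then $Q=E/(\Phi^\bi+\Psi^\bj)$ has dimension $m+1$. The next steps of the flags $\Phi_0,\ldots,\Phi_m$ give lines in $Q$, spanned by $v_0,\ldots,v_m$. The next steps of $\Psi_*,\Psi_m,\ldots,\Psi_{2m-1}$ similarly give $u_0,\ldots,u_m$. Any $m+1$ of these vectors are independent. After rescaling them, $v_j=\sum_i\hat B_{ij}u_i$ for a unique generic $m\times m$ matrix $B=B_{\bi\bj}(\bp)$. Define
\[
\partial\bp=\sum_{|\bi|=|\bj|=k}[B_{\bi\bj}(\bp)].
\]
This is $\Gamma$-invariant, and for $n=m$ it has a single term. Call a tuple \emph{admissible} if it satisfies \eqref{eq:trans} and all matrices arising from its subtuples of length $2m$ are admissible.

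\begin{lem}\label{lem:res}
The admissible tuples span a resolution $C_\bullet$ of the $\Gamma$-module $\Lambda$.
\end{lem}

\begin{proof}
It suffices to show that an admissible tuple stays admissible when a Zariski-general pair $(\Phi,\Psi)$ is placed in front of it. For a subspace $Y\subset E$ and general $\Psi$, we have $\dim(Y+\Psi^j)=\min(\dim Y+j,\dim(Y+V))$. The same holds for $\Phi$, with $E$ in place of $V$. This gives \eqref{eq:trans}.

In a new matrix $B_{\bi\bj}$, the vector $v_0$ may be varied freely while the other vectors are fixed. View the $v_j$ as points of the affine space with origin $u_0$ and with $u_1,\ldots,u_m$ at infinity. Let $\lambda_{IJ}$ be the linear form in the coordinates indexed by $I$ which equals $1$ at $v_j$ for $j\in J$. The matrix determinant lemma gives $1-1/z_{IJ}=\lambda_{IJ}(v_0)$. The projective hyperplane $\lambda_{IJ}=1$ is spanned by the $v_j$ with $j\in J$ and the $u_i$ with $0\neq i\notin I$. These hyperplanes are distinct, so the $z_{IJ}$ are distinct for general $v_0$.
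\end{proof}

Thus $\xi\in H_{2m-1}(\Gamma)$ determines a homology class of $(C_\bullet)_\Gamma$. Choose any cycle representing it, and let $\partial\xi$ be the resulting $\Lambda$-linear combination of admissible matrices. We extend $P_\zeta$ to such combinations multiplicatively.

\begin{thm}\label{thm:main}
There is a sign $\epsilon$, depending only on $m$, with the following property. For every infinite field $F$, every $n\geq m$ and every $\xi\in H_{2m-1}(\GL_n(F),\Z/N)$,
\[
c_\zeta(\xi)^\epsilon=P_\zeta(\partial\xi)\quad\text{in }F^{(m)\times}/N .
\]
If $[F(\mu_\ell):F]\geq m$, then $P_\zeta(\partial\xi)$ has a unique preimage $R_\zeta(\xi)$ in the $\chi^{1-m}$-eigenspace of $F_N^\times/N$, and $R_\zeta=c_\zeta^\epsilon$ on $K_{2m-1}(F;\Z/N)$.
\end{thm}

\begin{cor}
Let $F$ be infinite, let $N=\ell$ and suppose that $[F_N:F]\geq m\geq2$. Every $u$ in the $\chi^{1-m}$-eigenspace of $F_N^\times/N$ is a value of $R_\zeta$. So in $F^{(m)\times}/N$ it is a product of cyclic multiple polylogarithms of weight $m$ with arguments in $F$.
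\end{cor}

\begin{proof}
Let $\beta\in K_2(F_N;\Z/N)$ be the Bott element. The class $u*\beta^{m-1}$ is Galois invariant and $[F_N:F]$ is prime to $\ell$, so by transfer the class comes from $F$. By Soul\'e's product formula (\cite[II.3]{soule}) its Chern class is $u^{\pm(m-1)!}$. Finally, $\ell>m$.
\end{proof}

\begin{rem}
If $N=\ell$ and $d=[F_N:F]<m$, then $\chi^m=\chi^{m-d}$, so the whole eigenspace dies in $F^{(m-d+1)}\subset F^{(m)}$. A formula valid without any hypothesis must therefore live in a different field.
\end{rem}

Now let $F$ be arbitrary, and let $\xi\in H_{2m-1}(\GL_n(F))$ with $n\geq m$. Let $x\in H^2(\mu_N,\Lambda)$ be the first Chern class, over $\bar F$, of the tautological character. Let $\beta_k\in H_{2k}(\mu_N)$ be the generator dual to $x^k$. Multiplication of matrices by scalars gives
\[
\xi*\beta_{n-m}\in H_{2n-1}(\GL_n(F_N)).
\]
Represent this class by a cycle $\sum_sn_s\,s$ on a finite simplicial complex $\Sigma$ of dimension $2n-1$, with ordered vertices, carrying a local system of $n$-dimensional $F_N$-spaces.

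Give each vertex $a$ a vector $v_a$ and a covector $\phi_a$ whose coordinates are independent indeterminates. Let $K$ be the field which these generate over $F_N$. For faces $d,e$ of a common simplex, parallel transport defines
\[
B_{de}=(\phi_a(v_b))_{a\in d,\,b\in e}.
\]
If $\min(|d|,|e|)\leq n$, its entries are algebraically independent, so it is generic. Using Lemma \ref{lem:flat}, choose compatible flattenings of all $B_{de}$ with $|d|=|e|<n$. Let $K'$ be the fixed field of their common stabilizer in $G_K$. For $s=(s_0,\ldots,s_{2n-1})$ and $n-1\leq j\leq2n-1$, let $B_{s,j}$ be the $n\times n$ matrix $B_{de}$ with
\[
d=\{s_0,\ldots,s_{n-1}\},\qquad e=\{s_{n-1},\ldots,s_{2n-1}\}\setminus\{s_j\}.
\]

\begin{thm}\label{thm:exact}
Let $F$ be any field and let $N$ be any prime power invertible in $F$.
\begin{enumerate}
\item The field $K'$ is obtained from $K$ by $n-1$ Kummer extensions and is regular over $F_N$. In particular, $F_N^\times/N\to K'^\times/N$ is injective.
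\item With a sign depending only on $n$, we have in $K'^\times/N$
\[
c_\zeta(\xi)^{\pm1}=\prod_s\prod_{j=n-1}^{2n-1}P_\zeta(B_{s,j})^{(-1)^jn_s}.
\]
\end{enumerate}
\end{thm}

\section{The Euler class and the Bott element}\label{sec:bott}

The class $\beta_1$ is the homological Bott element used in \cite{hut}. The classes $\beta_k$ turn every Chern class into a top Chern class.

\begin{lem}\label{lem:bott}
We have $c_\zeta(\xi*\beta_{n-m})=c_\zeta(\xi)$.
\end{lem}

\begin{proof}
Let $\mathcal T$ be the tautological character of $\mu_N$ over $F_N$. Then $c_n(V\otimes\mathcal T)=\sum_ic_i(V)c_1(\mathcal T)^{n-i}$. For reasons of degree, the slant product of $c_i(V)$ with $\xi$ vanishes if $i<m$, and that of $c_1(\mathcal T)^{n-i}$ with $\beta_{n-m}$ vanishes if $i>m$. For $i=m$ the latter is $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
(1) Let $\mathcal F_r$ be the set of compatible systems of flattenings of the $B_{de}$ with $|d|=|e|\leq r$. By Lemma \ref{lem:flat}, the fibres of $\mathcal F_r\to\mathcal F_{r-1}$ are torsors under $\bigoplus\Lambda(r)$, the sum being over the pairs $(d,e)$ of size $r$. This gives the Kummer extensions.

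We show by induction that $\Pi=G_{K\bar F}$ is transitive on $\mathcal F_r$ for $r<n$. It follows that $[K'\bar F:K\bar F]=|\mathcal F_{n-1}|\geq[K':K]$, which proves regularity. The stabilizer in $\Pi$ of a point of $\mathcal F_{r-1}$ acts on its fibre through a group of translations $A\subset\bigoplus\Lambda(r)$. By transitivity on $\mathcal F_{r-1}$, this group does not depend on the point. We must show that it contains the summand indexed by any given $(d,e)$.

Consider the open subset of the space of all $(v_a,\phi_a)$ on which the $\phi_a$ with $a\in d$ are independent. There $B_{de}$ is a smooth map to the space of $r\times r$ matrices, with irreducible fibres. So $\det B_{de}=0$ defines a reduced irreducible divisor $D$.

Any other $B_{d'e'}$ of size at most $r$ is generic at some point of $D$. To see this, start from a general point. If there is some $b\in e\setminus e'$, replace $v_b$ by $0$. Otherwise $e=e'$ and there is some $a\in d\setminus d'$. In that case replace $\phi_a$ by a nonzero form killing the $v_b$ with $b\in e$; such a form exists because $r<n$. Either change lands in $D$ and leaves $B_{d'e'}$ unaltered. Hence a generator $\iota\in\Pi$ of the $\ell$-part of inertia along $D$ acts trivially on all these $\cH(B_{d'e'})$.

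For admissible $B$ of size $r$, the line $s\mathbf 1+(1-s)B$ crosses the divisor $\det=0$ transversally at $s=z_{I_BJ_B}$, where no other minor vanishes. So by \eqref{eq:mono}, $\iota-1$ maps $\cH(B_{de})$ onto $\gr_r$. The flattenings span $\cH(B_{de})$ and $\Lambda$ is local, so $\iota$ moves some flattening by a generator of $\gr_r$. Extend that flattening to a point of $\mathcal F_r$. Then $\iota$ translates this point by a generator of the required summand.

(2) Let $\Sigma_K$ be the union of the affine spaces $\{\sum_{b\in e}t_b=1\}$ over the simplices $e$ of $\Sigma$. The local system defines a vector bundle on $\Sigma_K$. Let $X$ be the complement of its zero section. By Mayer--Vietoris and homotopy invariance, $H_\bullet(X)$ is the group $H_\bullet(\Sigma,M)$ of Lemma \ref{lem:euler}, in weight $n$. We will lift $\sum n_ss$ to $H_{2n-1}(X)$.

Consider pairs $(d,e)$ of nonempty faces of a common simplex with $|d|+|e|\leq2n+1$. Write $Y^d_e$ and $\cH^d_e$ for the objects $Y_e$ and $\cH_e$ attached to $B_{de}$. Put $Y^d=\bigcup_eY^d_e\subset\Sigma_K$. As $d$ varies, the $Y^d$ form a semisimplicial variety, which maps to $X$ by the section $t\mapsto\sum t_bv_b$. Filter its total complex by $\dim d+\dim e$. By Lemma \ref{lem:flat}, the $p$th graded piece has homology only in degree $p$. As for a cell complex, the homology is therefore computed by
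\[
\mathcal C=\bigoplus_{d,e}\cH^d_e[\dim d+\dim e],
\]
whose differential is the alternating sum of the deletions. We obtain a $G_K$-equivariant map $H_\bullet(\mathcal C)\to H_\bullet(X)$.

Extend the chosen flattenings to compatible flattenings $\kappa_{de}$ of all these $B_{de}$. Let $\kappa^d_e\in\cH^d_e$ be the result of deleting the column $0$. By compatibility, $d\otimes e\mapsto\kappa^d_e$ is a chain map. Applying it to the Alexander--Whitney diagonal gives a cycle
\[
\tilde\xi=\sum_sn_s\sum_{p=0}^{2n-1}\kappa^{\{s_0,\ldots,s_p\}}_{\{s_p,\ldots,s_{2n-1}\}}.
\]
Its image in $H_{2n-1}(\Sigma)$ comes from the terms with $p=0$, and equals $\sum n_ss$.

Let $\sigma\in G_{K'}$. Each $(\sigma-1)\kappa_{de}$ lies in filtration $n$. Now $\gr_n\cH^d_e=0$ unless $|d|\geq n$ and $\dim e\geq n$, so only $p=n-1$ contributes to $(\sigma-1)\tilde\xi$. For that term, $(\sigma-1)\kappa_{de}$ is an $n$-cocycle on $\{0\}\cup e$. Its values on the faces containing $0$ are the $P_\zeta(B_{s,j})(\sigma)$. Hence its value on $e$ is
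\[
\pm\sum_j(-1)^jP_\zeta(B_{s,j})(\sigma).
\]

It remains to find the image in $H_{2n-1}(X)$ of the generator of $\gr_n\cH^d_e$. The section identifies the affine space of $e$ with the fibre $\mathbb A^n$, on which the $\phi_a$ with $a\in d$ are coordinates. The terms of $\mathcal C$ indexed by faces of $d$ and of $e$ compute the homology of $\mathbb A^n\setminus0$ from its standard open cover. The iterated Mayer--Vietoris boundary takes the generator of $H_{2n-1}(\mathbb A^n\setminus0)$ to $\pm$ the generator of $H_n(\Gm^n)$. So our generator maps to an element of degree $\pm1$ in $H_0(\Sigma)(n)$, with the same sign for every $s$. Lemmas \ref{lem:euler} and \ref{lem:bott} complete the proof.
\end{proof}

\section{The complex of flags}\label{sec:flags}

We use the notation $k$, $U$, $E$ of section \ref{sec:statements}. The second assertion of Theorem \ref{thm:main} follows from the first by Lemma \ref{lem:tower}. The first is an identity between continuous characters, so it suffices to check it at an element $\sigma\in G^m$, which we now fix.

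\subsection{Even complexes}
Call a bounded complex $M$ of $\Lambda[G_F]$-modules (bounded in the homological sense) \emph{even} if its odd homology vanishes and $G_F$ acts on $H_{2j}(M)$ by $\chi^j$. Put $\nu_jM=H_{2j}(M)[2j]$ and $\overline M=\tau_{\leq2n}\tau_{\geq2k}M$.

\begin{lem}\label{lem:theta}
For each diagram $M$ of even complexes there is a morphism $\theta:\nu_kM\to\nu_nM$, in the derived category of diagrams of $\Lambda$-modules, such that $\sigma-1$ equals the composite
\[
\overline M\to\nu_kM\xrightarrow{\ \theta\ }\nu_nM\to\overline M .
\]
These morphisms may be chosen compatibly with maps of diagrams and with change of the index category.
\end{lem}

\begin{proof}
Take a small full subcategory of even complexes containing all those under consideration. It suffices to treat its tautological diagram $M$ and pull back. Let $\cE^j$ be the group of morphisms $\tau_{\geq2\bullet}M\to\tau_{\geq2\bullet+2j}M$ in the filtered derived category of diagrams of $\Lambda$-modules. Let $t\in\cE^{-1}$ be given by the inclusions.

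The cone of $t$ is the associated graded object, with zero transition maps. Hence an element of $\cE^j$ lies in $t\cE^{j+1}$ exactly when all the induced morphisms $\nu_iM\to\nu_{i+j}M$ vanish. Since $g\in G_F$ acts on $\nu_iM$ by the scalar $\chi(g)^i$, Lemma \ref{lem:tower}(2) applies. Thus $\sigma-1=t^mu$ with $u\in\cE^m$, and we take $\theta=\gr_ku$.
\end{proof}

\subsection{Families of subspaces}
For subspaces $W,W'\subset E$, let $T(W,W')$ be the cone of
\[
C(\PP W\setminus\PP W')\to C(\PP W).
\]
It is covariant in $W$ and contravariant in $W'$. Suppose that $W$ and $W'$ are transversal, meaning that $W+W'=E$ or $W\cap W'=0$. By the Gysin isomorphism $T(W,W')$ is even, with
\begin{equation}\label{eq:T}
H_{2j}T(W,W')=\begin{cases}\Lambda(j),&\operatorname{codim}W'\leq j<\dim W,\\0,&\text{otherwise.}\end{cases}
\end{equation}
The generator is the class of a $j$-plane in $\PP W$. So all maps between nonzero groups induced by inclusions or by $\Gamma$ are the identity.

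Let $\cM$ and $\cL$ be finite regular cell complexes, regarded as posets of cells. Let $W$ on $\cM$ and $W'$ on $\cL$ be order-preserving families of subspaces of dimension greater than $k$. Assume that each member of the first is transversal to each member of the second. Let $\cM'\subset\cM$ and $\cL'\subset\cL$ be the subcomplexes on which the dimension is at most $n$.

Let $a$ be the diagram on $\cM$ which is $0$ on $\cM'$ and $\Lambda$ elsewhere, and define $b$ on $\cL^{\mathrm{op}}$ in the same way. Since $\dim E=n+k+1$, \eqref{eq:T} shows that on $\cM\times\cL^{\mathrm{op}}$
\[
\nu_kT=(\Lambda\boxtimes b)[2k],\qquad\nu_nT=(a\boxtimes\Lambda)[2n].
\]
Now $\RHom_{\cM}(\Lambda,a)$ and $\RHom_{\cL^{\mathrm{op}}}(b,\Lambda)$ are the relative cochain complexes of the barycentric subdivisions. In terms of cellular cochains we thus have a natural equivalence
\begin{equation}\label{eq:rhom}
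\RHom(\nu_kT,\nu_nT)\simeq C^\bullet(\cM,\cM')\otimes C^\bullet(\cL,\cL')[2m].
\end{equation}
Hence $\theta$ defines a class
\[
\theta(W,W')\in H^{2m}\bigl((\cM,\cM')\times(\cL,\cL')\bigr).
\]
By Lemma \ref{lem:theta}, it is natural under maps of posets. It is also natural under enlarging either family, which shrinks $\cM'$ or $\cL'$. The same holds equivariantly, and for diagrams of such data. We evaluate this class in two cases.

\begin{lem}\label{lem:two}\
\begin{enumerate}
\item Let $\cM$ be a point, with $W=E$. Let $\cL=\cJ$ be an interval, with $W'$ equal to $U$ and $V$ at the ends and to $E$ on the edge. The equivariant class
\[
\theta_\cJ\in H^{2m}_\Gamma(\cJ,\partial\cJ)=H^{2m-1}(\Gamma)
\]
takes the value $\pm c_\zeta(\xi)(\sigma)$ on $\xi$.
\item Let $\bp$, $\bi$, $\bj$ be as in the definition of $B_{\bi\bj}(\bp)$, and let $\cM$ and $\cL$ be $m$-simplices. For a face $e$, let $W(e)$ be $\Phi^\bi$ enlarged by the next step of each flag indexed by $e$. Define $W'$ likewise from $\Psi^\bj$. Then
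\[
\theta(W,W')=\pm P_\zeta(B_{\bi\bj}(\bp))(\sigma).
\]
\end{enumerate}
Both signs depend only on $m$.
\end{lem}

\begin{proof}
In both cases $\cM$ and $\cL$ are closed cells, and $\cM'$ and $\cL'$ are their boundaries. Let $\Tot$ denote the total cofibre in the $\cM$ direction and the total fibre in the $\cL^{\mathrm{op}}$ direction. The former is dual to $\RHom(-,a)$ and the latter is $\RHom(b,-)$. So $\Tot$ identifies \eqref{eq:rhom} with the complex of morphisms from
\[
\Tot\nu_kT=\Lambda[2k+\dim\cM]\quad\text{to}\quad\Tot\nu_nT=\Lambda[2n-\dim\cL].
\]
We may therefore compute $\Tot\theta$ instead of $\theta$. All shifts involving $k$ are even, so the signs will not depend on $k$.

(1) The inclusion $\PP U\subset\PP E\setminus\PP V$ is a homology equivalence. The resulting triangle $C(\PP U)\to T(E,E)\to T(E,V)$ is short exact on homology, so it remains a triangle after truncation. Hence $\Tot\overline T$ is the fibre of
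\[
\Lambda(k)[2k]=\overline{C(\PP U)}\to\overline{T(E,U)}=\Lambda(n)[2n].
\]
Under the Thom isomorphism, $C(\PP U)\to T(E,U)$ is the cap product with the Euler class of the normal bundle $V\otimes\mathcal O(1)$. This class is $\sum_ic_i(V)h^{n-i}$, where $h$ is the hyperplane class. The displayed map is its integral over $\PP U=\PP^k$, namely $c_m(V)$.

Thus $\Tot\overline T\simeq M(k)[2k]$, with $M$ as in Lemma \ref{lem:euler}. By Lemma \ref{lem:theta}, $(\sigma-1)\tilde\xi=\pm\theta_\cJ\cap\xi$ in $H_0(\Sigma)(m)$. Now take degrees.

(2) Here $\overline T\simeq T$. Let $W_0$ and $W_0'$ be the subspaces on the top cells. Then $E=\Phi^\bi\oplus\Psi^\bj\oplus(W_0\cap W_0')$, and we identify $W_0\cap W_0'$ with $Q$. The variety $\PP W_0\setminus\PP\Phi^\bi$ is a vector bundle of rank $k$ over $\PP Q$. Excision and its Thom class give an equivalence of diagrams
\[
T(W(e),W'(e'))\simeq T(v_e,u_{e'})(k)[2k],
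\]
where $v_e$ and $u_{e'}$ are the spans in $Q$ of the corresponding vectors.

The complement of $\PP u_{e'}$ is the union of the standard charts of $\PP Q$ indexed by the vertices outside $e'$. By Mayer--Vietoris, the total fibre of $T(v_e,u_{e'})$ over $e'$ is therefore $C(Y_e)$, for the matrix $B=B_{\bi\bj}(\bp)$. (The missing term $e'=\emptyset$ is zero.)

For $r\leq\dim e$, the total fibre of $\nu_r$ has one generator in degree $2r-p$ for each set of $p\leq r$ charts. It is a truncated augmented cochain complex of a simplex, so its homology lies in degree $r$. For $r>\dim e$ it vanishes. Thus the induced filtration on $C(Y_e)$ is the one used in Lemma \ref{lem:flat}, and
\[
\Tot T\simeq\cH(B)(k)[2k+m]
\]
as filtered objects. The generators of the two extreme graded pieces are, up to universal signs, the simplex and the torus. By Lemma \ref{lem:theta}, $\Tot\theta$ is the map $\gr_0\cH(B)\to\gr_m\cH(B)$ induced by $\sigma-1$. This is $P_\zeta(B)(\sigma)$.
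\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For an admissible tuple $\bp=(p_0,\ldots,p_q)$, let $\cM_\bp$ be the simplex
\[
\Bigl\{t\in\mathbb R_{\geq0}^{q+1}\ \Big|\ \sum_rt_r=k+1\Bigr\},
\]
subdivided by the hyperplanes $t_r\in\Z$. Define $\cL_\bp$ in the same way with one further coordinate $t_*$. On the open cell containing $t$, put $W=\Phi^{\lceil t\rceil}$, respectively $W'=\Psi^{\lceil t\rceil}$, where each coordinate is rounded up. By \eqref{eq:trans} these families satisfy the conditions above.

On a cell of dimension $r$, the subspace has dimension at most $k+1+r$. For $r>0$, equality forces the fractional parts of the coordinates to have sum $1$. Hence $\cM_\bp'$ and $\cL_\bp'$ contain the $(m-1)$-skeleta. In an $m$-dimensional face of the large simplex, the only $m$-cells which can lie outside these subcomplexes are the translates of the standard simplex by multi-indices of sum $k$. These all have the orientation of the face.

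These data are functorial for inclusions of subtuples and for $\Gamma$. So $\theta$ defines a class of degree $2m$ in the homotopy limit, over $\bp$ and $\Gamma$, of the complexes
\[
C^\bullet(\cM_\bp,\cM_\bp')\otimes C^\bullet(\cL_\bp,\cL_\bp').
\]
They vanish below degree $2m$. The class is therefore just a compatible, $\Gamma$-invariant family $\Theta$ of cocycles of bidegree $(m,m)$. Its value on a pair of cells is found by restricting to their closures.

Let $\partial_\bp\subset\cL_\bp'$ be the union of the base $t_*=0$ and the apex $t_*=k+1$. Define a map of posets $\varphi:\cL_\bp\to\cJ$ by sending the base to $V$, the apex to $U$ and all other cells to $E$. Then $W\subset E$ and $W'\subset\varphi$. Enlarging first $W$ and then $W'$, we see that $\Theta$ and $\varphi^*\theta_\cJ$ give the same class in the homotopy limit of the complexes
\[
C^\bullet(\cM_\bp)\otimes C^\bullet(\cL_\bp,\partial_\bp).
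\]

Pull this equality back along the natural chain map of degree $1$
\[
(p_0,\ldots,p_q)\mapsto\sum_{r=0}^q(p_0,\ldots,p_r)\times(p_r,\ldots,p_q,*),
\]
where the simplices on the right are subdivided. We obtain an equality in degree $2m-1$ in the $\Gamma$-equivariant cohomology of $C_\bullet$. By Lemma \ref{lem:res}, this group is $H^{2m-1}(\Gamma)$.

A vertex is sent to a path from the base to the apex, so $\varphi^*\theta_\cJ$ pulls back to $\pm\theta_\cJ$. In the pullback of $\Theta$ only the term $r=m$ survives. By Lemma \ref{lem:two}(2), this pullback is the invariant cocycle
\[
\bp\mapsto\pm\sum_{|\bi|=|\bj|=k}P_\zeta(B_{\bi\bj}(\bp))(\sigma).
\]
Evaluating on $\xi$ and using Lemma \ref{lem:two}(1) gives $c_\zeta(\xi)(\sigma)=\pm P_\zeta(\partial\xi)(\sigma)$.
\end{proof}

\section{Elements of finite order}\label{sec:eta}

The main calculation of \cite{hut} has the following form in weight $m$. It does not use the two theorems above.

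\begin{prop}\label{prop:eta}
Let $t\in\GL_n(F)$ satisfy $t^N=1$, with eigenvalues $\zeta^{a_1},\ldots,\zeta^{a_n}$. Let $\eta$ be the image of the standard generator of $H_{2m-1}(\Z/N,\Z)$ under $1\mapsto t$. Then
\[
c_\zeta(\eta)=\zeta^{\pm m\,\mathrm e_m(a_1,\ldots,a_n)},
\]
where $\mathrm e_m$ is the $m$th elementary symmetric function.
\end{prop}

\begin{proof}
Work over $F_N$, and let $\mathcal T$ be the character $1\mapsto\zeta$. The Whitney formula gives $c_m(V)=\mathrm e_m(a)\,c_1(\mathcal T)^m$. We have $c_1(\mathcal T)=x\pm u\cup(\zeta)$. Here $u\in H^1(\Z/N,\Lambda)$ is the identity, $x$ is its Bockstein up to sign, and $(\zeta)$ is the Kummer class of $\zeta$. The part of $c_1(\mathcal T)^m$ of Galois degree $1$ is $\pm m\,x^{m-1}u\cup(\zeta)$. Finally, $x^{m-1}u$ takes the value $\pm1$ on the standard generator.
\end{proof}

\begin{rem}
The element $\eta_\zeta$ of \cite{hut} is the case $m=n=2$, $a=(1,-1)$. So $c_\zeta(\eta_\zeta)=\zeta^{\pm2}$, whereas \cite[Theorem 3.1]{hut} states the value $\zeta$. The difference arises in \cite[Corollary 4.5]{hut}, where the Hurewicz image of $\zeta*\beta$ is identified with a class coming from $\GL_1$. But $c_2$ vanishes on $\GL_1$ and does not vanish on $\zeta*\beta$. The product in $K$-theory is induced by the virtual representation $(\mathcal T-1)\otimes(\mathcal T'-1)$, not by $\mathcal T\otimes\mathcal T'$.

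The map of Calegari, Garoufalidis and Zagier sends $\eta_\zeta$ to $\zeta^2$ (\cite[Theorem 7.4]{cgz}). Their constant is therefore $\gamma=\pm1$, in agreement with the exponent in Theorem \ref{thm:main}.
\end{rem}

\end{document}
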